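\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\def\endpf{$\triangle$}
\def\PP{{\mathbb P}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\cA{{\cal A}}
\def\cO{{\cal O}}
\def\m{{\mathfrak m}}
\def\mult{\operatorname{mult}}
\def\Hom{\operatorname{Hom}}
\def\Tor{\operatorname{Tor}}
\def\tr{\operatorname{tr}}
\def\gr{\operatorname{gr}}
\begin{document}
\title{Symmetric Cycles and Kummer Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction} \label{s.intro}
In this paper we show that the integral Hodge conjecture is false for
the Kummer variety of {\em every} complex abelian variety of dimension
$g \geq 5$. The Kummer variety of $A$ is the smooth projective variety
$X$ obtained by blowing up the singular points of $A/\pm 1$. For all
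$A$ we find non-algebraic integral Hodge classes on $X$ in each
codimension $c$ with $3 \leq c \leq g-2$. For $g \geq 3$ we also find
them in the two remaining codimensions, $c=2$ and $c=g-1$, unless $A$
is defined over a number field and has superspecial reduction at all
places above $2$ (Theorem \ref{t.main} and Corollary \ref{c.trans}).
That last case is left open.

Our starting point is the multiplicity of a symmetric subvariety of
$A$ at the points of order two. If the codimension is $c$, we prove
(Theorem \ref{t.trace}) that the multiplicity agrees mod $2$ with
$2^{-c}$ times a regular function on the $2$-adic group scheme of
$2$-torsion points. We then construct a monomial basis for the ring of
functions on this group scheme and estimate the valuations of its
members (Theorem \ref{t.basis}). Together these results restrict the
parities which an algebraic cycle can have along the exceptional
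divisors of $X$. Hodge classes do not obey the restriction.

The closest earlier work is that of Diaz \cite{D}. Using theorems of
Bloch and Esnault \cite{BE} and of Colliot-Th\'el\`ene and Voisin
\cite{CV}, he disproved the integral Hodge conjecture for $X$ when
$g=3$ and $A$ has good ordinary reduction at a place above $2$. He
raised two further problems: to extend this counterexample in
codimension two to $g>3$, which he reduced to a conjecture of Beauville
on Chow groups \cite[\S 4]{D}, and to decide whether the classes at
fault are certain halves of exceptional cycles \cite[\S 3]{D}. We
solve both (Corollary \ref{c.ord}). For the generic principally
polarized abelian variety we determine exactly which of these halves
are algebraic (Theorem \ref{t.generic}). The proofs make no use of
unramified cohomology, but the idea of studying divisibility by $p$ at
a place of residue characteristic $p$ is that of \cite{BE}.

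These examples differ in one respect from the familiar ones. The
classes of Atiyah and Hirzebruch \cite{AH} are non-algebraic for a
topological reason. Arguments by degeneration, such as those of
Koll\'ar \cite{K}, Benoist and Ottem \cite{BO}, and Engel, de Gaay
Fortman and Schreieder \cite{EGS}, apply to those members of a family
which admit a suitable specialization. Here the cohomology is torsion
free, and the classes we use are sums of classes each of which becomes
algebraic on some deformation of $X$. Nevertheless, for $g \geq 5$
there is no $A$ for which all of them are algebraic.

Section \ref{s.prelim} collects standard material on Kummer varieties
and on reduction at $2$. The theorem on multiplicities is proved in
Section \ref{s.mult}, and the monomial basis is constructed in Section
\ref{s.functions}. In Section \ref{s.hodge} we combine the two to
obtain the counterexamples. Section \ref{s.generic} treats the generic
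abelian variety.

\section{Preliminaries} \label{s.prelim}
We fix a complex abelian variety $A = \C^g/\Lambda$ of dimension
$g \geq 3$, and write $V=A[2]$, a vector space of dimension $2g$ over
$\F_2$. A closed subset of $A$ is {\em symmetric} if it is stable under
$-1$; it is always given its reduced structure. A class in integral
cohomology is {\em algebraic} if it is the class of a cycle with
integer coefficients.

\medskip

{\bf Kummer varieties} Let $\tilde{A}$ be the blow-up of $A$ along $V$
and let $X = \tilde{A}/\pm 1$. For each $\tau \in V$ there is an
exceptional divisor $D_\tau \simeq \PP^{g-1}$ in $X$, with normal
bundle $\cO(-2)$. The complement of these divisors is
$U = (A - V)/\pm 1$. By a theorem of Spanier \cite{Sp}, $H^*(X;\Z)$ is
torsion free.

Let $1 \leq c \leq g-1$, and let $\eta$ denote the hyperplane class of
$\PP^{g-1}$. For $\alpha \in H^{2c}(X;\Z)$ define a function
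$m_\alpha : V \rightarrow \Z$ by
$$\alpha|_{D_\tau} = m_\alpha(\tau)\,\eta^c .$$

\begin{lemma} \label{l.mult}
If $\alpha$ is algebraic, then $m_\alpha$ is congruent mod $2$ to a sum
of functions $\tau \mapsto \mult_\tau Z$, with $Z \subset A$ symmetric
of pure codimension $c$.
\end{lemma}
Proof: We may take $\alpha$ to be the class of a subvariety $\Gamma$.
If $\Gamma$ lies in some $D_\tau$, then $m_\alpha$ is even, because the
normal bundle is $\cO(-2)$. If not, the pullback of $\Gamma$ to
$\tilde{A}$ is the strict transform of a symmetric subset $Z$. Its
intersection with the exceptional divisor over $\tau$ has degree
$\mult_\tau Z$ \cite[\S 4.3]{Fulton}, and this divisor maps
isomorphically to $D_\tau$. \endpf

\medskip

{\bf Exceptional classes} Let $L_\tau \in H^{2c}(X;\Z)$ be the class of
a linear subspace of codimension $c-1$ in $D_\tau$. The degree of a
function $V \rightarrow \F_2$ is the least degree of a polynomial which
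represents it. For $c=2$ the following construction is essentially the
one in \cite[\S 3]{D}.

\begin{lemma} \label{l.half}
Let $f:V \rightarrow \F_2$ have degree at most $2c-1$. Then there is a
class $\alpha_f \in H^{2c}(X;\Z)$ such that
$$2\alpha_f = \sum_{f(\tau)=1} L_\tau .$$
It is a Hodge class, and $m_{\alpha_f} \equiv f$ mod $2$.
\end{lemma}
Proof: The fundamental group of $U$ is the group of transformations
$z \mapsto \pm z + \lambda$ of $\C^g$, with $\lambda \in \Lambda$. A
punctured tubular neighborhood of $D_\tau$ has the homotopy type of
$\R\PP^{2g-1}$. If $\tau$ is the image of $\lambda/2$, its fundamental
group is generated by $z \mapsto -z+\lambda$. Let $x$ be the generator
of $H^1(\R\PP^{2g-1};\F_2)$.

Let $\ell = \ell_0 + \epsilon$ be an affine function on $V$, with
$\ell_0$ linear and $\epsilon \in \F_2$. Send $z \mapsto z+\lambda$ to
$\ell_0(\lambda/2)$, and $z \mapsto -z + \lambda$ to $\ell(\lambda/2)$.
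This is a homomorphism, so it defines a class in $H^1(U;\F_2)$, which
restricts to $\ell(\tau)x$ near $D_\tau$. Now $f$ is a sum of products
of $2c-1$ affine functions. Hence some class in $H^{2c-1}(U;\F_2)$
restricts to $f(\tau)x^{2c-1}$ near $D_\tau$ for every $\tau$. Let
$\beta \in H^{2c}(U;\Z)$ be its Bockstein.

The group $H^{2c}(\R\PP^{2g-1};\Z) = \Z/2\Z$ is generated by the
Bockstein of $x^{2c-1}$, and also by the pullback of $\eta^c$. Regard
$f(\tau)$ as the integer $0$ or $1$. By the Mayer-Vietoris sequence
there is a class $\alpha_f$ on $X$ which restricts to $\beta$ on $U$
and to $-f(\tau)\eta^c$ on $D_\tau$. Since $2\beta=0$, the Gysin
sequence gives $2\alpha_f = \sum n_\tau L_\tau$ for some integers
$n_\tau$. Restriction to $D_\tau$ shows that $n_\tau = f(\tau)$.
\endpf

\medskip

{\bf Reduction at 2} By a {\em place above $2$} we mean a field
isomorphism $\C \simeq \overline{\Q}_2$. Fix one. There is a finite
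extension $K$ of $\Q_2$ over which $A$ and the points of $V$ are
defined, and such that $A$ extends to a semi-abelian scheme $\cA$ over
the ring of integers $R$ of $K$ \cite[Exp.\ IX]{SGA7}. Let $\varpi$ be
a uniformizer, $k$ the residue field, and $v$ the valuation with
$v(2)=1$.

The kernel $\cA[2]$ is flat and quasi-finite over $R$. Its finite part
$H$ is an open and closed subgroup scheme with the same special fiber.
The order of $H$ is $2^h$, where $2g-h$ is the toric rank of $\cA_k$.
Set
$$W = H(R) \subset V, \qquad B = \cO(H).$$
Then $W$ has dimension $h$, and evaluation identifies $B$ with a
subring of finite colength in the ring $R^W$ of all functions
$W \rightarrow R$. Let $I \subset B$ be the ideal of functions
vanishing at $0$. Multiplication by $2$ on $\cA$ acts by $2$ on the
cotangent module along the zero section, so
\begin{equation} \label{e.cot}
I/I^2 \simeq (R/2R)^g .
\end{equation}

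We say that $A$ has {\em ordinary} reduction at the given place if
$\cA_k$ is an ordinary abelian variety. After enlarging $K$, the
identity component of $H$ is then $\mu_2^g$. Its points form a subspace
$\mu \subset V$ of dimension $g$. We say that the reduction is {\em
superspecial} if $\cA_k$ is an abelian variety and $\cA_k[2]$ is the
kernel of the second iterate of Frobenius. This means that $\cA_k$ is
geometrically a product of supersingular elliptic curves \cite{O}.

We will need the structure theorem for connected finite group schemes
over a perfect field of characteristic $2$
\cite[\S\S 11.4, 14.4]{W}. The coordinate ring has the form
$k[x_1,\ldots,x_n]/(x_1^{2^{e_1}},\ldots,x_n^{2^{e_n}})$ with
$e_i \geq 1$. If every element of the maximal ideal has square zero,
then all $e_i$ are $1$, and any minimal set of generators of that ideal
may be taken for the $x_i$.

\section{Multiplicities of Symmetric Subvarieties} \label{s.mult}
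This section is devoted to the following theorem, which is the source
of all our restrictions on algebraic cycles.

\begin{thm} \label{t.trace}
Let $Z \subset A$ be symmetric of pure codimension $c$. Then there is a
function $\phi: W \rightarrow \Z$ with the following properties.

$(a)$ $\phi(\tau) \equiv \mult_\tau Z$ mod $2$ for all $\tau \in W$.

$(b)$ $2^c\phi$ lies in $B \otimes_R R'$, where $R'$ is the ring of
integers of a finite extension of $K$.
\end{thm}
Proof: The formation of $H$ commutes with extension of $K$, so we may
assume that $Z$ is defined over $K$. Write $\sigma$ for the involution
$-1$, and for $\tau \in W$ set
$$T(\tau) = \sum_i (-1)^i \tr\left(\sigma \mid
\Tor_i^{\cO_{A,\tau}}(\cO_{Z,\tau},K)\right).$$
Up to a constant this is the local term in the Lefschetz formula of
\cite{BFQ}.

\begin{lemma} \label{l.local}
$T(\tau)/2^c$ is an integer congruent to $\mult_\tau Z$ mod $2$.
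\end{lemma}
Proof of Lemma \ref{l.local}: Both numbers vanish if $\tau \notin Z$.
Otherwise put $M = \cO_{Z,\tau}$. Since $K$ has characteristic zero, we
can choose local parameters $z_1,\ldots,z_g$ on $A$ at $\tau$ with
$\sigma z_i = -z_i$. The Koszul complex of the $z_i$ on $M$ computes
the Tor groups, with their $\sigma$-action. Filter it by powers of the
maximal ideal, giving each exterior generator degree one. The
associated graded complex is the Koszul complex on $\gr M$. Its
homology is finite dimensional, and $\sigma$ acts on its part of degree
$j$ by $(-1)^j$. The spectral sequence of the filtration converges
\cite[Chapter IV, A.3]{Se}, so the two complexes give the same
alternating trace. Thus $T(\tau) = P(-1)$, where
$$P(t) = (1-t)^g \sum_j (\dim \gr_j M)\, t^j .$$
As $M$ has dimension $g-c$, we have $P(t) = (1-t)^c P_0(t)$, where
$P_0 \in \Z[t]$ and $P_0(1) = \mult_\tau Z$. Hence
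$T(\tau) = 2^cP_0(-1)$, and $P_0(-1) \equiv P_0(1)$ mod $2$. \endpf

\medskip

It remains to show that $T \in B$, for then $\phi = T/2^c$ has the
required properties. The ring $B$ is the product of the local rings
$\cO_{H,x}$ at the closed points $x$ of $H$, and we treat each factor
separately.

Let ${\cal Z}$ be the closure of $Z$ in $\cA$. The involution $\sigma$
acts on the regular local ring $\cO = \cO_{\cA,x}$ and on its quotient
$\cO_{{\cal Z},x}$. Any finite $\cO$-module with a semilinear involution
is an equivariant quotient of a finite free one, namely a sum of copies
of $\cO \oplus \sigma\cO$. Sufficiently high syzygies over $\cO$ are
free. Therefore $\cO_{{\cal Z},x}$ has a finite resolution $F_\bullet$
by finite free $\cO$-modules with compatible semilinear involutions.

Because $H$ is killed by $2$, the involution $\sigma$ is the identity
on the {\em scheme} $H$. It therefore acts linearly on the free
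$\cO_{H,x}$-modules $F_i \otimes_{\cO} \cO_{H,x}$, and we can form
$$\sum_i (-1)^i \tr\left(\sigma \mid F_i \otimes_{\cO} \cO_{H,x}\right)
\in \cO_{H,x}.$$
If $\tau \in W$ specializes to $x$, then $F_\bullet$ localizes to a
resolution of $\cO_{Z,\tau}$. So the value of this element at $\tau$ is
$T(\tau)$. \endpf

\section{Functions on the Scheme of 2-Torsion Points}
\label{s.functions}
To apply Theorem \ref{t.trace} we must know how $B$ sits inside $R^W$.
The description below holds for any type of reduction. It leads to
equations for $H$ which resemble those of Raynaud \cite{R}. For a set
$S$ of indices we write $Y_S = \prod_{i \in S} Y_i$, and likewise
$\pi_S$ and $y_S$, while $w_S = \sum_{i \in S} w_i$.

\begin{thm} \label{t.basis}
There are elements $Y_1,\ldots,Y_h \in I$ and nonzero elements
$\pi_1,\ldots,\pi_h \in R$ with the following properties.

$(a)$ The functions $Y_i/\pi_i$ take values in $R$. Their reductions
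$y_i:W \rightarrow k$ are additive and form a basis of $\Hom(W,k)$.

$(b)$ As $S$ runs over the subsets of $\{1,\ldots,h\}$, the $Y_S$ form
a basis of $B$, and the $Y_S/\pi_S$ form a basis of $R^W$.

$(c)$ Set $w_i = v(\pi_i)$ for $i \leq h$, and $w_i=0$ for
$h<i\leq 2g$. Let $s_j$ be the sum of the $j$ largest of the weights
$w_1,\ldots,w_{2g}$. Then
$$s_{2g} \geq g \qquad \mbox{and} \qquad s_g \geq 2g/3 .$$
The second inequality is strict unless the reduction is superspecial.
\end{thm}
Proof: We first prove (a) and (b). Choose a basis $b_\nu$ of $R^W$ and
integers $n_\nu \geq 0$ such that the $\varpi^{n_\nu}b_\nu$ form a
basis of $B$. Let $F_n \subset k^W$ be the image of
$\varpi^{-n}B \cap R^W$. It is spanned by the reductions of the $b_\nu$
with $n_\nu \leq n$. Since $B$ is a ring, $1 \in F_0$ and
$F_aF_b \subset F_{a+b}$. The comultiplication takes $B$ to
$B \otimes B$, and hence takes $F_n$ to $\sum_a F_a \otimes F_{n-a}$.

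The dual of $k^W$ is the group algebra $k[W]$. Give it the decreasing
filtration $F^n = (F_{n-1})^\perp$. Then $\gr k[W]$ is a commutative
graded Hopf algebra of dimension $2^h$. Every element of the
augmentation ideal $\m$ of $k[W]$ has square zero, so the same is true
in $\gr k[W]$. By the structure theorem,
$$\gr k[W] = k[t_1,\ldots,t_h]/(t_1^2,\ldots,t_h^2),$$
with $t_i$ homogeneous, say of degree $d_i$. Lift $t_i$ to an element
$\tilde{t}_i$ of $\m \cap F^{d_i}$. The squarefree monomials in the
$\tilde{t}_i$ form a basis of $k[W]$ adapted to the filtration, and
those with at least two factors span $\m^2$. Comparing the dimensions
of the graded pieces of $k^W$ and $k[W]$, we see that the numbers
$\sum_{i \in S} d_i$ are the $n_\nu$, in some order.

Let $y_i \in k^W$ be the member of the dual basis corresponding to
$\tilde{t}_i$. It lies in $F_{d_i}$. It kills $1$ and $\m^2$, so it is
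an additive function, and the $y_i$ form a basis of $\Hom(W,k)$. Put
$\pi_i = \varpi^{d_i}$, and choose $Y_i \in B$ so that $Y_i/\pi_i$ lies
in $R^W$ and lifts $y_i$. As $y_i(0)=0$, we may subtract the constant
$Y_i(0)$ and assume $Y_i \in I$. This proves (a).

The $y_i$ separate points, so they generate the algebra $k^W$. Each
$y_i^2$ is additive, and so is a linear combination of the $y_j$. Thus
the $y_S$ span $k^W$, and the $Y_S/\pi_S$ form a basis of $R^W$. The
span of the $Y_S$ is contained in $B$, and its colength in $R^W$ is
$\sum_S \sum_{i \in S} d_i = \sum n_\nu$. This is the colength of $B$,
which proves (b).

\medskip

For (c), write
$$Y_i^2 = \sum_{S \neq \emptyset} a_{iS}Y_S, \qquad a_{iS} \in R,$$
and let $a=(a_{ij})$ be the $h \times h$ matrix of coefficients with
$S = \{j\}$. Divide by $\pi_i^2$ and reduce mod $\varpi$. The $y_i^2$
form another basis of $\Hom(W,k)$, so we find that
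\begin{equation} \label{e.val}
v(a_{iS}) \geq 2w_i - w_S, \mbox{ with strict inequality if }
|S| \geq 2,
\end{equation}
and that
\begin{equation} \label{e.matrix}
a_{ij} = \pi_i^2\, u_{ij}\, \pi_j^{-1} \mbox{ for some matrix }
u \in GL_h(R).
\end{equation}
Let $N \subset I^2$ be the $R$-module spanned by the $Y_i^2$ and by the
$Y_S$ with $|S| \geq 2$. Then $a$ is a presentation matrix for $I/N$.

\begin{lemma} \label{l.gen}
$I^2 \subset N + \varpi I$.
\end{lemma}
Proof of Lemma \ref{l.gen}: Give $Y_i$ weight $w_i$. We must show that
every monomial $M$ of degree at least two in the $Y_i$ lies in
$N + \varpi I$. If $M$ has weight $w$, then by (b) the coefficient of
$Y_S$ in $M$ has valuation at least $w - w_S$. So $M \in \varpi I$ once
$w > s_{2g}$. The weights lie in a discrete set. We may therefore use
descending induction on the weight, and for a fixed weight, induction
on the degree.

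If $M$ is squarefree or has degree two, it lies in $N$. Otherwise
$M = Y_i^2M'$ with $M' \neq 1$. Modulo $\varpi I$, it is then a
combination of the monomials $Y_SM'$ for which $a_{iS}$ is a unit.
These have degree at least two. By (\ref{e.val}), each of them has
either larger weight than $M$, or the same weight and smaller degree.
\endpf

\medskip

By (\ref{e.cot}), the module $I/N$ maps onto $(R/2R)^g$. Hence
$s_{2g} = v(\det a) \geq g$. Lemma \ref{l.gen} shows that $a$ has
corank exactly $g$ mod $\varpi$. Enlarge $a$ and $u$ to
$2g \times 2g$ matrices by adding an identity block, and set $\pi_i=1$
for $i>h$. Then (\ref{e.matrix}) still holds, and $a$ has rank $g$ mod
$\varpi$. Choose a $g \times g$ minor of $a$ which is a unit, with rows
$P$ and columns $Q$. By (\ref{e.matrix}), $2w_P - w_Q \leq 0$. The sum
of the $g$ smallest weights is $s_{2g}-s_g$, so
\begin{equation} \label{e.chain}
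2(s_{2g} - s_g) \leq 2w_P \leq w_Q \leq s_g .
\end{equation}
Thus $3s_g \geq 2s_{2g} \geq 2g$.

Suppose now that $s_g = 2g/3$. Then $s_{2g}=g$, so that
$I/N \simeq (R/2R)^g$, and all minors of $a$ of size $g+1$ are
divisible by $2$. Moreover, equality holds throughout (\ref{e.chain}).
Hence the weights indexed by $P$ are the $g$ smallest, those indexed by
$Q$ are the $g$ largest, and the minor of $u$ on $P \times Q$ is a
unit. Some term in the expansion of our minor of $a$ is a unit. It
gives a bijection $i \mapsto i'$ from $P$ to $Q$ with
$w_{i'} \geq 2w_i$, and these are all equalities because $w_Q = 2w_P$.
So the $g$ largest weights are the doubles of the $g$ smallest.

Let $w$ be the smallest weight, and choose $i \notin P$ with
$w_i = 2w$. The rows of $u$ indexed by $P \cup \{i\}$ are independent
mod $\varpi$. There is therefore a $j \notin Q$ such that the minor of
$u$ on $(P \cup \{i\}) \times (Q \cup \{j\})$ is a unit. The
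corresponding minor of $a$ has valuation $2w_i - w_j$, so
$$1 \leq 2w_i - w_j \leq 3w .$$
Since $w_P = g/3$, it follows that $w_i = 1/3$ for $i \in P$, that
$w_j = 2/3$ for $j \in Q$, and that $Q$ is the complement of $P$. No
weight is zero, so $h=2g$ and $\cA_k$ is an abelian variety.

Let $G^r \subset B/\varpi B$ be the span of the $Y_S$ with
$w_S \geq r$. By (b), $G^rG^{r'} \subset G^{r+r'}$. Hence $B/\varpi B$
is local, with maximal ideal $G^{1/3}$. The square of this ideal lies
in $G^{2/3}$, and equals it, since both have codimension $g$ in
$G^{1/3}$. So any element $x$ which is part of a minimal set of
generators satisfies $x \equiv \sum_{i \in P} \lambda_iY_i$ mod
$G^{2/3}$, with the $\lambda_i \in k$ not all zero. For $j \in Q$ the
coefficient of $Y_j$ in $x^2$ is $\sum_i \lambda_i^2a_{ij}$. This is
nonzero for some $j$, so $x^2 \neq 0$. Thus in the structure theorem
for $H_k$ all $g$ exponents $e_i$ are at least $2$. Their sum is $2g$,
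so they all equal $2$. Then $\cA_k[2]$ is killed by the second iterate
of Frobenius, and is its whole kernel because the orders agree. The
reduction is superspecial. \endpf

\section{Construction of Non-Algebraic Hodge Classes} \label{s.hodge}
We can now prove the main theorem.

\begin{thm} \label{t.main}
Let $X$ be the Kummer variety of a complex abelian variety $A$ of
dimension $g \geq 3$. Assume one of the following.

$(a)$ $3 \leq c \leq g-2$.

$(b)$ $2 \leq c \leq g-1$, and there is a place above $2$ at which the
reduction of $A$ is not superspecial.

Then there is a function $f:V \rightarrow \F_2$ of degree at most
$2c-1$ such that the Hodge class $\alpha_f \in H^{2c}(X;\Z)$ is not
algebraic.
\end{thm}
Proof: Fix a place above $2$, arbitrary in case (a) and not
superspecial in case (b). We use the notation of Theorem
\ref{t.basis}. Let ${\cal P}_c \subset k^W$ be the span of the $y_S$
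with $w_S \leq c$.

We claim that if $\alpha \in H^{2c}(X;\Z)$ is algebraic, then the
reduction mod $2$ of $m_\alpha|_W$ lies in ${\cal P}_c$. By Lemma
\ref{l.mult}, it is enough to check this for the function $\phi$ of
Theorem \ref{t.trace}. Write $\phi = \sum \lambda_S Y_S/\pi_S$ with
$\lambda_S \in R$. Since $2^c\phi \in B \otimes R'$, we have
$v(\lambda_S) \geq w_S - c$. So $\lambda_S$ reduces to zero whenever
$w_S>c$, and the claim follows.

Next we show that $s_{2c-1}>c$. The sequence $s_0=0,s_1,\ldots,s_{2g}$
is concave. If $2c-1 \leq g$, then
$$s_{2c-1} \geq \frac{2c-1}{g}\,s_g \geq \frac{4c-2}{3} \geq c .$$
The middle inequality is strict in case (b), and the last is strict in
case (a). If $2c-1>g$, put $t = (2c-1-g)/g$, so that $0<t<1$. Then
$$s_{2c-1} \geq (1-t)s_g + t s_{2g} \geq \frac{g+2c-1}{3} \geq c .$$
Again the middle inequality is strict in case (b), and the last in
case (a).

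Discarding the weights with index greater than $h$, which are zero, we
obtain $S \subset \{1,\ldots,h\}$ with $|S| \leq 2c-1$ and $w_S>c$.
Then $y_S \notin {\cal P}_c$. Each $y_i$ is a $k$-linear combination of
linear forms $W \rightarrow \F_2$. Hence some product of $|S|$ such
forms is not in ${\cal P}_c$. Extend these forms to $V$ and let $f$ be
their product. By Lemma \ref{l.half} and the claim, $\alpha_f$ is not
algebraic. \endpf

\begin{cor} \label{c.trans}
If $A$ cannot be defined over a number field, then the integral Hodge
conjecture fails for $X$ in every codimension $c$ with
$2 \leq c \leq g-1$.
\end{cor}
Proof: Suppose that the reduction is superspecial at all places above
$2$. A polarization and a level $3$ structure on $A$ determine a
complex point $x$ of a fine moduli scheme ${\cal M}$, quasi-projective
over $\Z[1/3]$ \cite[Chapter 7]{GIT}. There are finitely many
superspecial abelian varieties of dimension $g$ over
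$\overline{\F}_2$, and each has finitely many polarizations of a given
degree up to automorphism \cite{NN}. So the superspecial points of
${\cal M}$ in characteristic $2$ lie in a single affine open set. This
set contains $x$, and the coordinates of $x$ are integral under every
isomorphism $\C \simeq \overline{\Q}_2$. They must be algebraic
numbers, a contradiction. Thus Theorem \ref{t.main}(b) applies.
\endpf

\medskip

For ordinary reduction the classes can be written down directly. The
case $c=2$ of the next corollary answers the two questions of Diaz
recalled in the introduction.

\begin{cor} \label{c.ord}
Suppose that $A$ has ordinary reduction at a place above $2$, and let
$2 \leq c \leq g-1$. If $\alpha \in H^{2c}(X;\Z)$ is algebraic, then
$m_\alpha$ mod $2$ has degree at most $c$ on $\mu$. In particular, if
$f$ is a product of $c+1$ linear forms on $V$ whose restrictions to
$\mu$ are independent, then $\alpha_f$ is not algebraic.
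\end{cor}
Proof: Write the coordinate characters of $\mu_2^g$ as
$\chi_i = 1-2\ell_i$, where $\ell_i$ takes the values $0$ and $1$ on
$\mu$. The functions
$$\prod_{i \in S}(1-\chi_i) = 2^{|S|}\prod_{i \in S}\ell_i$$
form a basis of the coordinate ring of $\mu_2^g$. Let $\phi$ be as in
Theorem \ref{t.trace}, and write
$\phi|_\mu = \sum n_S\prod_{i \in S}\ell_i$ with $n_S \in \Z$. Since
$2^c\phi$ is regular on $\mu_2^g$, the integer $n_S$ is even for
$|S|>c$. Lemma \ref{l.mult} now gives the first statement. The second
follows from Lemma \ref{l.half}, because $c+1 \leq 2c-1$. \endpf

\medskip

{\bf Remark 1.} The exception in Theorem \ref{t.main} arises only when
$g$ of the weights are $1/3$ and the others are $2/3$. This happens for
$A=E^g$, where $E$ is the curve $y^2+y=x^3$. Then $s_3=2$ and
$s_{2g-3}=g-1$, and our method gives no information for $c=2$ or
$c=g-1$.

\medskip

{\bf Remark 2.} Individual classes $\alpha_f$ can be algebraic. Let
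$A=A' \times A''$ with $\dim A''=c$, and let $\tau \in A''$ have order
two. The images in $X$ of the strict transforms of $A' \times 0$ and
$A' \times \tau$ differ by a rational combination of the $L_{\tau'}$.
This shows that $\alpha_f$ is algebraic when $f$ is the characteristic
function of $A'[2] \times \{0,\tau\}$. Translations, and deformations
through complex tori, carry this subspace to any affine subspace of
codimension $2c-1$. The characteristic functions of these span all
functions of degree at most $2c-1$. So no obstruction which is additive
and invariant under deformation can detect the classes of Theorem
\ref{t.main}.

\section{The generic principally polarized abelian variety}
\label{s.generic}
In this section $c=2$, and $A$ is principally polarized and {\em
generic}, meaning that its moduli point lies on no proper subvariety
defined over $\Q$. Let $e$ be the Weil pairing on $V$, with values in
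$\F_2$. Choose a symmetric theta divisor $\Theta$, and set
$q(\tau) = \mult_\tau\Theta$ mod $2$. This is a function of degree two
whose associated bilinear form is $e$ \cite[\S 2]{M}.

\begin{thm} \label{t.generic}
Let $f:V \rightarrow \F_2$ have degree at most three. Then
$\alpha_f \in H^4(X;\Z)$ is algebraic if and only if $f - q\ell$ has
degree at most two for some linear form $\ell$. Consequently the
$\alpha_f$ generate a subgroup $(\Z/2\Z)^{\binom{2g}{3}-2g}$ in the
group of integral Hodge classes modulo algebraic classes.
\end{thm}
Proof: Modulo the algebraic classes $L_\tau$, the class $\alpha_f$ is
additive in $f$. For an affine function $\ell$, Lemma \ref{l.half} in
codimension one gives a class
$\delta_\ell = \frac{1}{2}\sum_{\ell(\tau)=1}[D_\tau]$. It is algebraic
by the Lefschetz $(1,1)$ theorem. For any divisor class $\gamma$,
$$\delta_\ell \cdot \gamma =
\frac{1}{2}\sum_{\ell(\tau)=1} m_\gamma(\tau)L_\tau .$$
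Taking $\gamma = \delta_{\ell'}$, we see that $\alpha_{\ell\ell'}$ is
algebraic. Taking for $\gamma$ the divisor on $X$ determined by
$\Theta$, we see that $\alpha_{q\ell}$ is algebraic. So the condition
is sufficient. For the converse we need a lemma.

\begin{lemma} \label{l.lag}
Every maximal isotropic subspace of $V$ is the subspace $\mu$ for some
place above $2$ at which $A$ has ordinary reduction.
\end{lemma}
Proof of Lemma \ref{l.lag}: The liftings of an ordinary principally
polarized abelian variety over a finite field of characteristic $2$
form a $2$-adic polydisc of dimension $g(g+1)/2$. Avoiding countably
many proper subvarieties, we find a lifting $A_0$ over
$\overline{\Q}_2$ which is generic. Its subspace $\mu$ is isotropic,
since there is no nonzero homomorphism from $\mu_2^g$ to its Cartier
dual. Choose symplectic level $2$ structures on $A$ and $A_0$ under
which the given subspace corresponds to $\mu$. We obtain two geometric
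generic points of the moduli space with level $2$ structure, which is
irreducible over $\Q$. Some isomorphism $\C \simeq \overline{\Q}_2$
takes one to the other. \endpf

\medskip

Suppose that $\alpha_f$ is algebraic. The third finite difference of
$f$ is an alternating trilinear form $\omega$ on $V$, and
$f \mapsto \omega$ identifies functions of degree at most three, modulo
those of degree at most two, with $\bigwedge^3V^*$. By Corollary
\ref{c.ord} and Lemma \ref{l.lag}, $\omega$ vanishes on every triple of
mutually orthogonal vectors.

Choose a symplectic basis consisting of pairs $x_i,x_i'$. Then $\omega$
vanishes on any three basis vectors taken from different pairs. Let $z$
be a basis vector, and let $i \neq j$ index two pairs not containing
$z$. The vectors $x_i+x_j$, $x_i'+x_j'$ and $z$ are mutually
orthogonal, so
$$\omega(x_i,x_i',z) = \omega(x_j,x_j',z).$$
Call this common value $\ell(z)$, and extend $\ell$ linearly. Then
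$\omega$ and $e \wedge \ell$ agree on all triples of basis vectors.
Since $e \wedge \ell$ is the third difference of $q\ell$, the function
$f-q\ell$ has degree at most two.

Finally, the map $\ell \mapsto e \wedge \ell$ is injective, so its
cokernel in $\bigwedge^3V^*$ has dimension $\binom{2g}{3}-2g$. \endpf

\end{document}
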